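\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\dual}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]

\begin{document}
\title{\Large\bf Uniqueness and non-uniqueness in dynamic Signorini problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper answers the uniqueness question for frictionless dynamic contact with a rigid obstacle in dimension $d\ge2$. For isotropic linear elastodynamics, uniqueness fails in every smooth body: a $C^\infty$ force acting on a body at rest can produce two $C^\infty$ motions, both satisfying the energy identity. For the wave equation in a domain with smooth compact boundary, uniqueness holds if and only if the complement is a finite union of disjoint convex bodies. For the diffusion-wave equation of order $1<\alpha<2$ it holds in all these domains. Uniqueness follows from coercivity of the Dirichlet-to-Neumann map on initial time intervals and a Gr\"onwall inequality of energy type. The counterexamples are built from the surface waves on which this coercivity fails.
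\end{abstract}

\section{Introduction}
Fix $T>0$ and a domain $\Omega\subset\mathbb R^d$, $d\ge2$, whose boundary $\Gamma$ is nonempty, compact and $C^\infty$, with outer unit normal $\nu$. Our subject is the dynamic Signorini problem
\begin{equation}\label{eq:model}
\begin{cases}
u_{tt}-\cL u=f & \text{in }\Omega\times(0,T),\\
\cB u=Ne,\quad N\ge0,\quad u\cdot e\ge0,\quad N\,u\cdot e=0 & \text{on }\Gamma\times(0,T),\\
u(0)=u_0,\quad u_t(0)=u_1,
\end{cases}
\end{equation}
where $u$ and the contact pressure $N$ are unknown. Two cases are treated.
\begin{itemize}
\item[(W)] The wave equation: $u$ is scalar, $\cL=\Delta$, $\cB=\partial_\nu$ and $e=1$.
\item[(E)] Elastodynamics: $u$ is $\mathbb R^d$-valued, $\cL u=\dv\sigma(u)$, $\cB u=\sigma(u)\nu$ and $e=-\nu$. Here $\sigma(u)=\lambda(\dv u)I+\mu(\nabla u+\nabla u^T)$ with constants $\lambda,\mu>0$.
\end{itemize}

Earlier results fall into three groups. The first concerns flat geometry. Lebeau and Schatzman \cite{LS} proved existence, uniqueness and energy conservation for (W) in a half-space, using the positivity of the explicit Dirichlet-to-Neumann symbol $(s^2+|\xi|^2)^{1/2}$. The second gives existence without uniqueness. Kim \cite{Kim} obtained weak solutions of (W) in smooth bounded domains, and there is an existence theory for viscoelastic bodies, including bodies with singular memory \cite{EJK}. The third consists of counterexamples for other contact models. With finitely many degrees of freedom, a smooth force need not determine the motion even if an impact law is prescribed; see \cite{Sch,Bal} and the discussion of Bressan's example in \cite{Bal}. Stewart \cite{Ste} found non-uniqueness for scalar convolution complementarity problems of index between one and two, which arise for viscoelastic rods.

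These counterexamples do not decide the question for \eqref{eq:model}, as the half-space theorem shows. The well-posedness of (E) is a long-standing open problem of contact mechanics; see \cite{EJK,DEP,CHR}. We know of no earlier proof or disproof of uniqueness for (E) with $d\ge2$, or for (W) with a curved boundary.

Our uniqueness proof parallels an argument of Li, Wang and Xie \cite{LWX} for semilinear fractional diffusion equations. They use the coercivity of the memory operator on every initial interval $(0,t)$, and remove lower order terms by a Gr\"onwall inequality formulated in the energy norm. We argue similarly on $\Gamma$, where the memory operator is the Dirichlet-to-Neumann map and the lower order terms come from curvature; in the fractional case we use two of their lemmas. We then show that where coercivity fails, uniqueness fails too. The results are the following.
\begin{itemize}
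\item For (W), finite energy weak solutions are unique if $\mathbb R^d\setminus\Omega$ is a finite union of disjoint convex bodies.
\item For (W) in every other domain, in particular in every bounded one, there are $C^\infty$ data with two $C^\infty$ solutions.
\item For (E), there are such data in every domain. In both cases the two solutions satisfy the energy identity, so neither regularity nor energy conservation restores uniqueness.
\item If $\partial_t^2$ in (W) is replaced by a fractional derivative of order $1<\alpha<2$, weak solutions are unique in every domain.
\end{itemize}
Existence of solutions for general data is not addressed.

Section~\ref{sec:pre} collects notation and linear estimates. Section~\ref{sec:uniq} proves uniqueness, and Section~\ref{sec:non} constructs the counterexamples. The boundary layer expansions needed there are given in Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:pre}
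Let $\D_{0+}^\beta$ and $\D_{T-}^\beta$ be the left and right Riemann--Liouville derivatives, so that $\D_{0+}^1=\partial_t=-\D_{T-}^1$. As in \cite{LWX}, for $0<\beta\le1$ the space ${}_0H^\beta(0,T;X)$ is obtained by interpolation between $L^2(0,T;X)$ and the $H^1$ functions vanishing at $0$. The space ${}^0H^\beta(0,T;X)$ is defined likewise at $T$. We write $\nm{\cdot}_\Gamma$ for the norm of $L^2(\Gamma)$, $\nm{\cdot}_{\Sigma_t}$ for that of $L^2(\Gamma\times(0,t))$, and $\dual{\cdot,\cdot}$ for the pairing of $H^{-1/2}(\Gamma)$ with $H^{1/2}(\Gamma)$. The symbol $\partial^i$ stands for any derivative of order $i$.

\begin{lem}[{\cite[Lemmas 2.2 and 3.5]{LWX}}]\label{lem:LWX}
Let $0<\beta<1/2$. If $g$ is smooth in time and vanishes near $0$, then
\[
\int_0^t\dual{\D_{0+}^{2\beta}g,g}\ge\cos(\beta\pi)\nm{\D_{0+}^\beta g}_{\Sigma_t}^2 .
\]
If $g\in{}_0H^\beta(0,T;L^2(\Gamma))$ satisfies $\nm{\D_{0+}^\beta g}_{\Sigma_t}^2\le\epsilon+C_0\nm{g}_{\Sigma_t}^2$ for all $0<t<T$, then $\nm{\D_{0+}^\beta g}_{\Sigma_T}\le C_{\beta,C_0,T}\sqrt\epsilon$.
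\end{lem}
The second assertion is stated in \cite{LWX} for scalar functions. Its proof is unchanged for Hilbert space values, and it is applied there in that form. The next lemma is the classical fact that positive real symbols are passive.

\begin{lem}\label{lem:passive}
Let $M(s):H^{1/2}(\Gamma)\to H^{-1/2}(\Gamma)$ be analytic in $\re s>0$ and polynomially bounded in each half-plane $\re s\ge\gamma>0$. Assume that $\re\dual{M(s)g,g}\ge0$ for all $s$ and $g$. Then the Laplace multiplier $M(\partial_t)$ satisfies
\[
\re\int_0^t\dual{M(\partial_t)g,g}\ge0\quad\text{for all }t>0,\ g\in C_c^\infty((0,\infty);H^{1/2}(\Gamma)).
\]
\end{lem}
\begin{proof}
For $\gamma,\epsilon>0$, the symbol $M_\epsilon(s)=M\big(\gamma+\frac{s-\gamma}{1+\epsilon(s-\gamma)}\big)$ is bounded and analytic in $\re s\ge\gamma$. Thus $M_\epsilon(\partial_t)$ is causal and bounded between the $L^2$ spaces with weight $e^{-2\gamma t}$, and it is accretive by Plancherel's theorem. Applying it to $g1_{(0,t)}$ gives $\re\int_0^te^{-2\gamma t'}\dual{M_\epsilon(\partial_t)g,g}\,dt'\ge0$. Let $\epsilon\to0$ by dominated convergence, and then let $\gamma\to0$.
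\end{proof}

Near $\Gamma$ we write points of $\overline\Omega$ as $x-y\nu(x)$, with $x\in\Gamma$ and $0\le y\le y_0$. With the shape operator $S=-\nabla_\Gamma\nu$,
\begin{equation}\label{eq:normal}
\Delta=J^{-1}\partial_yJ\partial_y+J^{-1}\dv_\Gamma J(I+yS)^{-2}\nabla_\Gamma,\qquad J=\det(I+yS).
\end{equation}
We fix a smooth cutoff $\chi_1(y)$ that equals $1$ for $y\le y_0/2$ and $0$ for $y\ge y_0$.

Call $\Gamma$ \emph{concave} if $S\ge0$ everywhere. A closed, connected, locally convex set is convex (Tietze--Nakajima). Hence $\Gamma$ is concave exactly when $\mathbb R^d\setminus\Omega$ is a finite union of disjoint compact convex bodies.

Finally, consider in either case the linear problem
\begin{equation}\label{eq:lin}
w_{tt}-\cL w=F,\qquad\cB w=G,\qquad w=0\text{ for }t\le0,
\end{equation}
where $F$ and $G$ are smooth, vanish for $t\le0$, and $F$ is supported in $y\le y_0$. We use the following standard consequences of energy estimates, Korn's inequality and elliptic regularity. The solution is smooth, and signals travel with speed at most some $c_*$. For each $k$ there is $k'$ such that, for $t\le T$,
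\begin{equation}\label{eq:Ck}
\nm w_{C^k(\overline\Omega\times[0,t])}\le C\big(\nm F_{C^{k'}(\overline\Omega\times[0,t])}+\nm G_{C^{k'}(\Gamma\times[0,t])}\big).
\end{equation}
If $G=0$ and $k\ge2$, then, with $\nm\cdot$ the norm of $L^2(\Omega)$,
\begin{equation}\label{eq:Hk}
\begin{aligned}
\nm{w(t)}&\le\int_0^t(t-t')\nm{F(t')}\,dt',\\
\nm{w(t)}_{H^k(\Omega)}&\le C\sum_{i\le k-1}\int_0^t\nm{\partial_t^iF}+C\sum_{i\le k-2}\nm{\partial^iF(t)}.
\end{aligned}
\end{equation}
For $F=0$ and $G=Ne$ we put $RN=w\cdot e|_\Gamma$. Note also that $\cB(y\,v(x))=\mathsf B(x)v(x)$ on $\Gamma$, where $\mathsf B=-1$ in case (W) and $\mathsf B=-\mu I-(\lambda+\mu)\nu\otimes\nu$ in case (E). Since $\mathsf B$ is invertible, any smooth values of $u$ and $\cB u$ on $\Gamma$ are attained by a smooth $u$ supported in $y\le y_0$.

\begin{lem}\label{lem:short}
Let $N$ be smooth and supported in a space-time ball of radius $\vartheta\le\min\{1,t\}$ centred at $(x,t)$. If $|\partial^iN|\le B\vartheta^{-i}$ for $i\le d+1$ at times up to $t$, then $|RN(x,t)|\le CB\vartheta$.
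\end{lem}
\begin{proof}
Put $v=y\chi_1(y/\vartheta)\mathsf B^{-1}Ne$, which vanishes on $\Gamma$. Then $w-v$ solves \eqref{eq:lin} with $G=0$ and with a source $F$ supported in a ball of radius $C\vartheta$, where $|\partial^iF|\le CB\vartheta^{-1-i}$ for $i\le d-1$. By \eqref{eq:Hk}, the $L^2$ and $H^d$ norms of $(w-v)(t)$ are at most $CB\vartheta^{1+d/2}$ and $CB\vartheta^{1-d/2}$. Now use $\nm\cdot_{L^\infty}^2\le C\nm\cdot_{L^2}\nm\cdot_{H^d}$.
\end{proof}

\section{Uniqueness}\label{sec:uniq}
Let $1<\alpha\le2$, $u_0\in H^1(\Omega)$, $u_1\in L^2(\Omega)$ and $f\in L^2(\Omega\times(0,T))$. This section treats
\begin{equation}\label{eq:frac}
\D_{0+}^\alpha(u-u_0-tu_1)-\Delta u=f
\end{equation}
with the boundary conditions of case (W). Put
\begin{align*}
\mathcal X&={}_0H^{\alpha/2}(0,T;L^2(\Omega))\cap L^2(0,T;H^1(\Omega)),\\
\mathcal Y&={}^0H^{\alpha/2}(0,T;L^2(\Omega))\cap L^2(0,T;H^1(\Omega)),
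\end{align*}
and let $(\cdot,\cdot)$ be the inner product of $L^2(\Omega\times(0,T))$. A \emph{weak solution} is a function $u\in u_0+\mathcal X$ with $u\ge0$ on $\Gamma$ such that
\begin{equation}\label{eq:VI}
\big(\D_{0+}^{\alpha/2}(u-u_0-tu_1),\D_{T-}^{\alpha/2}v\big)+(\nabla u,\nabla v)\ge(f,v)
\end{equation}
for all $v\in\mathcal Y$ that vanish near $t=T$ and satisfy $u+v\ge0$ on $\Gamma$. For $\alpha=2$ this is the usual variational form of \eqref{eq:model} in $H^1(\Omega\times(0,T))$. No energy inequality is assumed.

\begin{thm}\label{thm:uniq}
Assume that $1<\alpha<2$, or that $\alpha=2$ and $\Gamma$ is concave. Then there is at most one weak solution.
\end{thm}

The proof needs one symbol estimate for each case. For $\re z>0$, let $\Lambda(z)g=\partial_\nu U$, where $U\in H^1(\Omega)$ solves $\Delta U=z^2U$ with trace $g$.

\begin{lem}\label{lem:sector}
If $\alpha<2$, there are $c,C>0$ such that
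\[
\re\dual{\Lambda(z)g,g}\ge(c|z|-C)\nm g_\Gamma^2\quad\text{whenever }|\arg z|\le\alpha\pi/4 .
\]
\end{lem}
\begin{proof}
We may take $g$ smooth. Let $a(U,v)=\int_\Omega\nabla U\cdot\nabla\bar v+z^2U\bar v$ and $\nm v_z^2=\nm{\nabla v}^2+|z|^2\nm v^2$. Then $|a(v,v)|\ge\cos(\alpha\pi/4)\nm v_z^2$.

The eigenvalues of $K=(z^2+1-\Delta_\Gamma)^{1/2}$ lie in the sector $|\arg|\le\alpha\pi/4$, and their moduli are comparable to those of $(|z|^2+1-\Delta_\Gamma)^{1/2}$. Put $[g]^2=\re\dual{Kg,g}$, $V_0=e^{-yK}g$ and $V=\chi_1V_0$. Expansion in eigenfunctions of $\Delta_\Gamma$ gives $(1+|z|)\nm g_\Gamma^2+\nm V_z^2\le C[g]^2$. It also shows that $V_0$, $y\partial_yV_0$, $y\nabla_\Gamma V_0$ and $zyV_0$ are bounded in $L^2(\Gamma\times\mathbb R_+)$ by $C\nm g_\Gamma$.

Test $(-\partial_y^2-\Delta_\Gamma+z^2+1)V_0=0$ with $\chi_1v$, where $v\in H^1(\Omega)$. Since $J-1$, $(I+yS)^{-2}-I$ and $\chi_1'$ are $O(y)$,
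\[
|a(V,v)-\dual{Kg,v}|\le C\nm g_\Gamma\big(\nm v_z+\nm v_{L^2(y<y_0)}\big)\le C\nm g_\Gamma\big(\nm v_z+\nm v_\Gamma\big).
\]
The choice $v=U-V$ gives $\nm{U-V}_z\le C\nm g_\Gamma$. The choice $v=V$ then gives
\[
\dual{\Lambda(z)g,g}=a(V,V)+a(U-V,V)=\dual{Kg,g}+O(\nm g_\Gamma[g]),
\]
and Young's inequality finishes the proof.
\end{proof}

For concave $\Gamma$, define on the whole cylinder $\Gamma\times\mathbb R_+$
\begin{gather*}
\Delta_0=\partial_y^2+\dv_\Gamma(I+yS)^{-2}\nabla_\Gamma,\\
\mathcal H=\{V:\ V,\ \partial_yV,\ (I+yS)^{-1}\nabla_\Gamma V\in L^2(\Gamma\times\mathbb R_+)\}.
\end{gather*}
For $\re s>0$, let $\Lambda_0(s)g=-\partial_yV|_{y=0}$, where $V\in\mathcal H$ solves $\Delta_0V=s^2V$ with trace $g$. The form of this problem is coercive after multiplication by $\bar s$. Hence $\Lambda_0$ is analytic, and polynomially bounded in $\re s\ge\gamma>0$. The same holds for $\Lambda$.

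The next proof uses complex scaling up to the boundary, a device from the theory of resonances of convex obstacles \cite{SZ}.

\begin{lem}\label{lem:scaling}
If $\Gamma$ is concave, then $\re\dual{\Lambda_0(s)g,g}\ge\re s\,\nm g_\Gamma^2$ for $\re s>0$.
\end{lem}
\begin{proof}
Consider on $\mathcal H$ the forms
\[
b_s(V,V')=\int_0^\infty\!\!\int_\Gamma s\big(\partial_yV\,\partial_y\overline{V'}+V\overline{V'}\big)+s(s+yS)^{-2}\nabla_\Gamma V\cdot\nabla_\Gamma\overline{V'} .
\]
If $r\ge0$, then $\arg(s+r)$ lies between $0$ and $\arg s$, so $|\arg(s(s+r)^{-2})|\le|\arg s|$. Moreover, $|s(s+r)^{-2}|$ is comparable to $(1+r)^{-2}$, locally uniformly in $s$. Apply this to the eigenvalues $r$ of $yS$. It follows that $b_s$, $\re s>0$, is an analytic family of bounded forms with coercive real part.

Let $V_s\in\mathcal H$ have trace $g$ and satisfy $b_s(V_s,V')=0$ for all $V'$ of trace zero. If $V^*$ is a fixed extension of $g$, then $b_s(V_s,V_s)=b_s(V_s,V^*)$, which is analytic in $s$. For real $s$, the dilation $y\mapsto sy$ shows that this number equals $\dual{\Lambda_0(s)g,g}$. By the identity theorem the two agree for $\re s>0$. Therefore
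\[
\re\dual{\Lambda_0(s)g,g}\ge\re s\int_0^\infty\!\!\int_\Gamma|\partial_yV_s|^2+|V_s|^2\ge\re s\,\nm g_\Gamma^2.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:coer}
Under the hypotheses of Theorem~\ref{thm:uniq}, let $w\in C^\infty([0,T];H^1(\Omega))$ vanish near $t=0$ and solve $\D_{0+}^\alpha w=\Delta w$. Then $g=w|_\Gamma$ determines $w$, and for $t\le T$,
\begin{equation}\label{eq:coer}
\int_0^t\dual{\partial_\nu w,g}+C\nm g_{\Sigma_t}^2\ge
\begin{cases}
c\nm{\D_{0+}^{\alpha/4}g}_{\Sigma_t}^2&\text{if }\alpha<2,\\
\frac12\nm{g(t)}_\Gamma^2&\text{if }\alpha=2,\ t\le y_0/2.
\end{cases}
\end{equation}
\end{lem}
\begin{proof}
If $g=0$ on $(0,t)$, testing with $w_t$ and using the positivity of $\D_{0+}^{\alpha-1}$ gives $w=0$ there. So, after extending $g$ to a compactly supported function of time, we may compute $w$ by the Laplace transform.

For $\alpha<2$ this gives $\partial_\nu w=\Lambda(\partial_t^{\alpha/2})g$. By Lemma~\ref{lem:sector}, Lemma~\ref{lem:passive} applies to $M(s)=\Lambda(s^{\alpha/2})-cs^{\alpha/2}+C$. The first part of Lemma~\ref{lem:LWX} then yields \eqref{eq:coer}.

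Let $\alpha=2$ and $t\le y_0/2$. Up to time $t$, the function $w$ is supported in $y\le y_0/2$. By \eqref{eq:normal}, $V=J^{1/2}w$ solves $V_{tt}-\Delta_0V=-q_0V$, where $q_0=J^{-1/2}\Delta_0J^{1/2}$ is bounded on this support. Write $V=V_0+Z$, where $V_0$ solves $\partial_t^2V_0=\Delta_0V_0$ with trace $g$ and zero initial data. Then
\[
\partial_\nu w=\Lambda_0(\partial_t)g-\partial_yZ|_{y=0}+\tfrac12(\operatorname{tr}S)g .
\]
The function $Z$ has zero Dirichlet and initial data, and source $-q_0V$. The hidden regularity estimates for the Dirichlet problem \cite{LLT} give
\[
\nm{\partial_yZ}_{\Sigma_t}\le C\nm w_{L^2(\Omega\times(0,t))}\le C\nm g_{\Sigma_t}.
\]
The first inequality comes from the multiplier $\partial_yZ$, and the second is the dual of the same estimate for $\Delta$. Finally, Lemmas~\ref{lem:scaling} and~\ref{lem:passive}, with $M(s)=\Lambda_0(s)-s$, give $\int_0^t\dual{\Lambda_0(\partial_t)g,g}\ge\frac12\nm{g(t)}_\Gamma^2$.
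\end{proof}

\medskip\noindent{\bf Proof of Theorem~\ref{thm:uniq}.}
Let $u,\tilde u$ be weak solutions, $w=u-\tilde u\in\mathcal X$ and $g=w|_\Gamma$. Test functions of trace zero show that $w$, extended by zero, solves $\D_{0+}^\alpha w=\Delta w$ in $\Omega\times(-\infty,T)$.

Let $\rho:[0,T]\to[0,1]$ be smooth, nonincreasing and zero near $T$. In \eqref{eq:VI} we may take $v=-\rho w$ for $u$ and $v=\rho w$ for $\tilde u$. Adding the results gives
\[
\mathcal A(w):=\big(\D_{0+}^{\alpha/2}w,\D_{T-}^{\alpha/2}(\rho w)\big)+(\nabla w,\rho\nabla w)\le0 .
\]
Let $w_n$ be the convolution of $w$ in time with a mollifier compactly supported in $(0,1/n)$, and let $g_n$ be its trace. Lemma~\ref{lem:coer} applies to $w_n$, and
\[
\mathcal A(w_n)=\int_0^T\rho\dual{\partial_\nu w_n,g_n}=-\int_0^T\rho'(t)\int_0^t\dual{\partial_\nu w_n,g_n}\,dt .
\]
We have $w_n\to w$ in $\mathcal X$, so $\mathcal A(w_n)\to\mathcal A(w)$. The inequality $\nm v_\Gamma^2\le C\nm v\nm v_{H^1(\Omega)}$ and the Fourier transform in time show that $g_n\to g$ in $H^{\alpha/4}(0,T;L^2(\Gamma))$. We insert \eqref{eq:coer}, pass to the limit and vary $\rho$.

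If $\alpha<2$, the result is $\nm{\D_{0+}^{\alpha/4}g}_{\Sigma_t}^2\le C\nm g_{\Sigma_t}^2$ for $0<t<T$. Lemma~\ref{lem:LWX}, with $\epsilon\to0$, gives $g=0$. Hence $w_n=0$ for all $n$, and $w=0$.

If $\alpha=2$, the result is $\nm{g(t)}_\Gamma^2\le C\nm g_{\Sigma_t}^2$ for almost every $t<\min\{T,y_0/2\}$. By the classical Gr\"onwall inequality $g$, and hence $w$, vanishes on this interval. Finitely many repetitions reach $T$.
\hfill$\blacksquare$

\section{Non-uniqueness}\label{sec:non}
The main result of the paper is the following.

\begin{thm}\label{thm:non}
Consider case \textup{(E)}, or case \textup{(W)} with $\Gamma$ not concave. There is $f\in C^\infty(\overline\Omega\times(-\infty,T])$, of bounded support and zero for $t\le0$, for which \eqref{eq:model} with $u_0=u_1=0$ has two $C^\infty$ solutions of bounded support. They differ on every interval $(0,t)$, and both satisfy the energy identity.
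\end{thm}

Such solutions are weak solutions, so Theorem~\ref{thm:uniq} gives a characterization.

\begin{cor}
In case \textup{(W)}, weak solutions are unique for all data if and only if $\mathbb R^d\setminus\Omega$ is a finite union of disjoint convex bodies.
\end{cor}

\begin{rem}
The force is flat at $t=0$. We make no claim for analytic data, for which uniqueness holds in finite dimensions \cite{Bal}, or for $f=0$.
\end{rem}

\begin{rem}
We look for $N\ne0$ with $N\cdot RN\le0$ pointwise, and use $N^+$ and $N^-$ as the two contact pressures. This reduction goes back to Mandelbaum and is used in \cite{Ste}. Passing a solution through infinitely many frequencies as $t\downarrow0$ is an idea from the counterexamples in \cite{Plis,CDS}.

Our $N$ is a standing whispering gallery wave in case \textup{(W)}, and a standing Rayleigh wave in case \textup{(E)}. It is driven just above resonance, where the displacement opposes the force. Growth requires a small phase shift, which would violate the sign condition near the nodes. Lemma~\ref{lem:profile} removes the force near the nodes without changing its resonant part.
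\end{rem}

Fix $b\in C_c^\infty(-1,1)$ with $b\ge0$ and $\sum_{j\in\mathbb Z}b(z-j)=1$. For an integer $n\ge1$ put $\varrho=(n+1)/n$ and
\[
F(z,\xi)=\sum_{j\in\mathbb Z}b(z-j)\cos(\varrho^j\xi),\qquad W(z,\xi,\eta)=F(z,\xi)+F(z,\eta).
\]
For $z$ in a bounded interval, the functions $F(z,\cdot)$ have a common period. We write $\av$ for the mean over a period. It is essential that $\delta$ below does not depend on $n$.

\begin{lem}\label{lem:profile}
Let $\delta=2^{-16}$. For every $n$ there is a smooth real function $P(z,\xi,\eta)$, having in $\xi$ and in $\eta$ every period of $F(z,\cdot)$, such that
\begin{enumerate}
\item[\textup{(i)}] $PW\le0$, and $P=0$ where $|W|\le\delta$;
\item[\textup{(ii)}] $\av_\eta P=-F(z,\xi)$ and $\av_\xi P=-F(z,\eta)$;
\item[\textup{(iii)}] $P(z+1,\xi,\eta)=P(z,\varrho\xi,\varrho\eta)$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $z$ and write $F=F(z,\cdot)$. At most two terms of $F$ are nonzero, so $|F|\le1$, $\av F=0$ and $\av F^2\ge1/4$. Hence $\av F^\pm\ge1/8$, and each set $\{\pm F\ge1/16\}$ fills at least $1/16$ of a period.

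Choose smooth functions $k_0,k_1,a_+$ with values in $[0,1]$ as follows:
\begin{itemize}
\item $k_0=1$ on $[-\delta,\delta]$ and $k_0=0$ outside $[-2\delta,2\delta]$;
\item $k_1(X)=0$ for $X\le1/32$ and $k_1(X)=1$ for $X\ge1/16$;
\item $a_+(X)=0$ for $X\le-1/64$ and $a_+(X)=1$ for $X\ge1/64$.
\end{itemize}
Put $a_-=1-a_+$ and
\begin{gather*}
r(X)=\av\big[(X+F)k_0(X+F)\big],\qquad r_\pm=a_\pm r,\\
m_\pm=\av r_\pm(F),\qquad k_\pm(X)=\frac{k_1(\pm X)}{\av k_1(\pm F)},\\
K(X,X')=\sum_\pm\big[r_\pm(X)k_\pm(X')+k_\pm(X)r_\pm(X')-m_\pm k_\pm(X)k_\pm(X')\big].
\end{gather*}
The function $K$ is symmetric, vanishes for $|X+X'|\le1/64$, and satisfies $\av K(X,F)=r(X)$. Since $|r|\le2\delta$ and $0\le k_\pm\le16$, we have $|K|\le576\delta<1/64$. Therefore
\[
Q(X,X')=-(X+X')\big(1-k_0(X+X')\big)-K(X,X')
\]
vanishes for $|X+X'|\le\delta$, and satisfies $(X+X')Q\le0$ and $\av Q(X,F)=-X$.

Set $P=Q(F(z,\xi),F(z,\eta))$. This gives (i) and (ii). The function $Q$ depends on $z$ only through averages of smooth functions of $F(z,\cdot)$. Thus $P$ is smooth, and (iii) follows from $F(z+1,\xi)=F(z,\varrho\xi)$.
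\end{proof}

\begin{lem}\label{lem:response}
Assume the hypotheses of Theorem~\ref{thm:non}. Let $(p,q)=(6,4)$ in case \textup{(W)} and $(p,q)=(2,2)$ in case \textup{(E)}. One can choose $x_0\in\Gamma$, an integer $n$, constants $\gamma,h_0>0$, a real polynomial $\theta$ with $\theta'(0)>0$, and real $\chi,\varphi\in C^\infty(\Gamma)$ with $\chi\ge0$, $\chi=1$ near $x_0$ and $\varphi(x_0)=0$, so that the following holds. For $t>0$ put
\begin{gather*}
A(t)=e^{-\gamma/t},\quad z(t)=\log_\varrho t^{-p},\quad\Xi(x,t)=\big(z(t),\theta(t)+\varphi(x),\theta(t)-\varphi(x)\big),\\
N_0=h_0^{-1}t^{-q}A(t)\chi(x)P(\Xi),
\end{gather*}
and put $N_0=0$ for $t\le0$. Then, for $x$ near $x_0$ and small $t>0$,
\begin{equation}\label{eq:response}
|RN_0-A\,W(\Xi)|\le\tfrac12\delta A .
\end{equation}
\end{lem}
The proof is in Appendix~\ref{sec:app}. By periodicity and Lemma~\ref{lem:profile}(iii),
\begin{equation}\label{eq:flat}
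|\partial^iN_0|\le C_it^{-4-6i}A(t)\quad\text{for }0<t\le1,
\end{equation}
so $N_0$ is smooth across $t=0$.

\medskip\noindent{\bf Proof of Theorem~\ref{thm:non}.}
First, we cut off $N_0$ along a spacelike surface, since \eqref{eq:response} is only local. For small $t_0\in(0,T)$ put
\[
\psi=t_0-t-|x-x_0|^2,\qquad N=\zeta(\psi/t^7)N_0,
\]
where $\zeta:\mathbb R\to[0,1]$ is smooth, $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. Then $N$ is smooth and $|\partial^iN|\le C_it^{-4-7i}A(t)$, with constants independent of $t_0$.

Let $t>0$ and $\psi(x,t)\ge0$. For small $t_0$, every point $(x',t')$ of the backward cone $|x'-x|\le c_*(t-t')$, $t'>0$, satisfies $\psi(x',t')\ge(t-t')/2$. So in this cone $N_0-N$ vanishes unless $t-t'\le2t^7$. By finite propagation speed, $R(N_0-N)(x,t)$ is unchanged if we cut off $N_0-N$ smoothly to a ball of radius $Ct^7$ about $(x,t)$. Lemma~\ref{lem:short}, with $B=Ct^{-4}A(t)$, gives
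\[
|R(N_0-N)(x,t)|\le Ct^3A(t).
\]
Together with \eqref{eq:response}, this shows that for small $t_0$,
\begin{equation}\label{eq:close}
|RN-A\,W(\Xi)|\le\tfrac34\delta A\quad\text{on }\{\psi\ge0,\ t>0\}.
\end{equation}
Put $A_1=\delta A/4$. By Lemma~\ref{lem:profile}(i),
\begin{equation}\label{eq:sign}
RN\le-A_1\ \text{ where }N>0,\qquad RN\ge A_1\ \text{ where }N<0 .
\end{equation}

Next, we build the solutions. By Lemma~\ref{lem:profile}(i), $N^\pm=\pm N\zeta(\mp W(\Xi)/\delta)$. These functions are therefore smooth, also across $t=0$. Choose a smooth $\Psi$ with $\Psi(r)\ge r^+$ for all $r$ and $\Psi(r)=r^+$ for $|r|\ge1$. Define
\[
g=A_1\Psi(RN/A_1)\ \text{ for }t>0,\qquad g=0\ \text{ for }t\le0 .
\]
By \eqref{eq:Ck}, each derivative of $RN$ is $O(t^{-C}A(t))$ as $t\downarrow0$, for some $C$ depending on its order. The same then holds for $g$, so $g$ is smooth. By the choice of $\Psi$ and \eqref{eq:sign},
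\[
g\ge0,\qquad g-RN\ge0,\qquad gN^+=0,\qquad(g-RN)N^-=0 .
\]
Take a smooth $u$, supported in $y\le y_0$ and zero for $t\le0$, with $u=ge$ and $\cB u=N^+e$ on $\Gamma$. Put $f=u_{tt}-\cL u$. Let $w$ solve \eqref{eq:lin} with no source and with boundary data $Ne$, and put $\tilde u=u-w$. On $\Gamma$ we have $\tilde u\cdot e=g-RN$ and $\cB\tilde u=N^-e$. Thus $u$ and $\tilde u$ both solve \eqref{eq:model} with the force $f$.

They differ at arbitrarily small times. Indeed, $b(0)=1$, and for large $j$ the phase $\varrho^j\theta(t)$ runs through a full period while $b(z(t)-j)\ge3/4$. At a time in this range with $\cos(\varrho^j\theta(t))=1$ we have $W(\Xi(x_0,t))\ge1$. Then $RN(x_0,t)\ne0$ by \eqref{eq:close}.

Finally, $u\cdot e$ vanishes on the open set $\{N^+>0\}$, so $N^+u_t\cdot e=0$. The contact force does no work, and integration by parts gives the energy identity. The same argument applies to $\tilde u$.
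\hfill$\blacksquare$

\begin{rem}
The construction is local. For small $T$, the function $w$ is supported near $x_0$, and $g$ may be multiplied by a nonnegative cutoff equal to $1$ on that support. So short-time non-uniqueness persists when the boundary away from $x_0$ is clamped or free.
\end{rem}

\appendix
\section{Proof of Lemma~\ref{lem:response}}\label{sec:app}
Given $x_0\in\Gamma$ and a unit tangent vector $v$ at $x_0$, choose $\varphi$ with $\varphi(x_0)=0$, $\nabla_\Gamma\varphi(x_0)=v$ and $|\nabla_\Gamma\varphi|=1$ near $x_0$. A signed geodesic distance has these properties. The cutoff $\chi$ will be supported in this neighbourhood.

\medskip\noindent{\bf Step 1: decomposition into modes.}
By Lemma~\ref{lem:profile}(iii), $P=\sum_jP_0(z-j,\varrho^j\xi,\varrho^j\eta)$, where
\[
P_0=b(z)\big(-\cos\xi-\cos\eta+P+W\big).
\]
The frequencies of $P_0$ in $\xi$ and $\eta$ are multiples of $\omega_0=1/(n(n+1))$. By (ii), $P+W$ has mean zero in each of the two variables. So it contains only exponentials $e^{i(k_1\xi+k_2\eta)}$ with $k_1k_2\ne0$. With $l=k_1+k_2$ and $m=k_1-k_2$, we get
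\[
P_0(z,\theta+\varphi,\theta-\varphi)=\sum_{l,m}c_{lm}(z)e^{i(l\theta+m\varphi)} .
\]
The coefficients and their derivatives decrease rapidly in $(l,m)$. The four \emph{resonant} modes $|l|=|m|=1$ have $c_{lm}=-b/2$. All other modes present satisfy $|l^2-m^2|\ge4\omega_0^2$.

For the $j$th term put $\varepsilon=\varrho^{-j/p}$ and $t=\varepsilon\tau$. This term of $N_0$ is supported in $\tau\in I=[\varrho^{-1/p},\varrho^{1/p}]$, and equals
\[
\varepsilon^{-q}\sum_{l,m}d_{lm}E_{lm},\qquad
\begin{aligned}
d_{lm}&=h_0^{-1}\tau^{-q}\chi\,c_{lm}(\log_\varrho\tau^{-p}),\\
E_{lm}&=A(t)e^{i\varepsilon^{-p}(l\theta(t)+m\varphi(x))}.
\end{aligned}
\]

\medskip\noindent{\bf Step 2: a general expansion.}
Let $\mathcal S$ be the class of families $V_{\varepsilon lm}(x,\tau,Y)$ of smooth functions, with $Y\ge0$ and support in $x\in\operatorname{supp}\chi$, $\tau\in I$, whose derivatives of all orders decrease rapidly in $(Y,l,m)$, uniformly in $\varepsilon$. Define $\mathcal S_0$ in the same way without $Y$. Call a differential operator in $(x,\tau,Y)$ \emph{tame} if its coefficients and all their derivatives grow at most polynomially in $(Y,l,m)$, uniformly in $\varepsilon$. Tame operators preserve $\mathcal S$.

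For each mode, Steps 3 and 4 specify a stretched variable $Y$, equal to $y$ times a negative power of $\varepsilon$, and an extension $E$ of $E_{lm}$ to $y>0$, such that
\begin{equation}\label{eq:conj}
E^{-1}(\partial_t^2-\cL)E=\varepsilon^{-a}(L_0+\varepsilon L_1),\qquad E^{-1}\cB E=\varepsilon^{-a'}(B_0+\varepsilon B_1).
\end{equation}
Here all four operators are tame and $a'\ge q$, with equality for resonant modes. The smooth functions of $y$ occurring in $L_1$ are extended to $y>y_0$ with compact support. In each case we shall have the following property.
\begin{quote}
$(*)$ The problem $L_0V=\Phi$, $B_0V|_{Y=0}=\Phi_0$ has a solution $V\in\mathcal S$ whenever $\Phi\in\mathcal S$ and $\Phi_0\in\mathcal S_0$.
\end{quote}
For the second order problems below, $(*)$ follows from coercivity with polynomially bounded constants. The Lax--Milgram lemma gives $V$. Testing with bounded truncations of $(1+Y)^{2i}$ times $V$ gives weighted bounds by induction on $i$. Derivatives in $x$ and $\tau$ are estimated by differentiating the problem, and derivatives in $Y$ by the equation itself.

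Define $V_i\in\mathcal S$ by
\[
L_0V_0=0,\quad B_0V_0=d_{lm}e,\qquad L_0V_{i+1}=-L_1V_i,\quad B_0V_{i+1}=-B_1V_i .
\]
At $Y=0$ we have $V_0\cdot e=H_{lm}d_{lm}$, with a factor $H_{lm}(x,\tau)$ determined by $(L_0,B_0)$. The function
\[
\chi_1(y)\sum_{l,m}\varepsilon^{a'-q}E\sum_{i<M}\varepsilon^iV_i
\]
solves \eqref{eq:lin} for the $j$th term of $N_0$, up to interior and boundary residuals supported in $\tau\in I$. Their derivatives of order $k$ are $O(\varepsilon^{M-C_k}A(t))$, with $C_k$ independent of $M$. The cutoff $\chi_1$ contributes $O(\varepsilon^\infty A(t))$, by rapid decrease in $Y$.

Take $M$ large. Since $A$ is increasing, \eqref{eq:Ck} bounds the difference from the exact solution by $C\varepsilon A(t)$ for all $t\le T$. This difference vanishes for $t\le\varrho^{-1/p}\varepsilon$. Summing a geometric series in $j$, we obtain, where $\chi=1$,
\begin{equation}\label{eq:expansion}
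\frac{RN_0}{A}=\sum_j\sum_{l,m}\varepsilon^{a'-q}\frac{H_{lm}}{h_0\tau^q}\,c_{lm}(z-j)e^{i\varrho^j(l\theta+m\varphi)}+O(t).
\end{equation}
If $H_{lm}/(h_0\tau^q)$ were $-1$, the resonant terms would sum to $W(\Xi)$. At most two indices $j$ are active at a time. Hence it suffices to arrange that
\begin{enumerate}
\item[(a)] $|H_{lm}/(h_0\tau^q)+1|\le\delta/8$ for resonant modes, $\tau\in I$ and $x\in\operatorname{supp}\chi$;
\item[(b)] for each large $j$, the other modes contribute at most $\delta/16$ to \eqref{eq:expansion}.
\end{enumerate}
The total error is then at most $\delta/4+\delta/8+O(t)$, which proves \eqref{eq:response}. All parameters are fixed before $t$ is taken small.

\medskip\noindent{\bf Step 3: case (W).}
Since $\Gamma$ is not concave, we can choose $x_0$ and $v$ so that $\kappa=-S\nabla_\Gamma\varphi\cdot\nabla_\Gamma\varphi$ has a positive value $\kappa_0$ at $x_0$. We take $\chi$ supported in $\{\kappa>0\}$. By \eqref{eq:normal}, $|\nabla\varphi|^2=1+2\kappa y+O(y^2)$. Put
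\[
\beta=(2\kappa_0)^{2/3},\qquad\theta(t)=t+\beta t^5/5,\qquad\varsigma=\gamma\tau^{-2}+il\beta\tau^4 .
\]
Conjugation by $E_{lm}$ turns $\partial_t$ into $il\varepsilon^{-6}+\varepsilon^{-2}\varsigma+\varepsilon^{-1}\partial_\tau$. It therefore turns $\partial_t^2$ into $-l^2\varepsilon^{-12}+2il\varsigma\varepsilon^{-8}$ plus $\varepsilon^{-7}$ times a tame operator. There are three kinds of modes.

\emph{Modes with $|m|>|l|$.} Take $E=E_{lm}$ and $y=\varepsilon^6Y$. Then \eqref{eq:conj} holds with $(a,a')=(12,6)$ and
\[
L_0=-\partial_Y^2+m^2-l^2,\qquad B_0=-\partial_Y .
\]
This problem is coercive because $m^2-l^2\ge4\omega_0^2$.

\emph{Modes with $|l|>|m|$.} Put $k=-\operatorname{sgn}(l)\sqrt{l^2-m^2}$ and $k'=-\kappa m^2/(2k)$. Then
\[
|\nabla(m\varphi+ky+k'y^2)|^2=l^2+y^2r(x,y),
\]
where $r$ is real and smooth, with polynomial bounds in $(l,m)$. Take $E=E_{lm}e^{i\varepsilon^{-6}(ky+k'y^2)}$ and $y=\varepsilon^2Y$. Then \eqref{eq:conj} holds with $(a,a')=(8,6)$ and
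\[
L_0=-2ik\partial_Y+2il\varsigma+r(x,0)Y^2,\qquad B_0=-ik .
\]
Since $\re(l\varsigma/k)\le-\gamma\tau^{-2}$, the propagator of $L_0$ from $Y'$ to $Y\ge Y'$ has modulus at most $e^{-\gamma\tau^{-2}(Y-Y')}$. Variation of constants gives $(*)$.

For these two kinds $a'-q=2$, so (b) holds.

\emph{Resonant modes.} Take $E=E_{lm}$ and $y=\varepsilon^4Y$, the usual whispering gallery scale \cite{BB}. Then \eqref{eq:conj} holds with $(a,a')=(8,4)$ and
\[
L_0=-\partial_Y^2+2\kappa Y+2il\varsigma,\qquad B_0=-\partial_Y .
\]
The imaginary part $2l\gamma\tau^{-2}$ of the potential is nonzero and independent of $Y$. So the modulus of the quadratic form controls $\int|V'|^2+(1+Y)|V|^2$, and $(*)$ holds. Solving Airy's equation gives
\[
H_{lm}=-(2\kappa)^{-1/3}\frac{\Ai(Z)}{\Ai'(Z)},\qquad Z=(2\kappa)^{-2/3}\big(2il\gamma\tau^{-2}-2\beta\tau^4\big).
\]
At $(\kappa,\tau,\gamma)=(\kappa_0,1,0)$ we have $Z=-2$. This lies between the first zeros $-2.33\ldots$ of $\Ai$ and $-1.01\ldots$ of $\Ai'$, where both functions are positive. Put
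\[
h_0=(2\kappa_0)^{-1/3}\Ai(-2)/\Ai'(-2)>0 .
\]
By continuity, (a) holds if $\gamma>0$ and $\operatorname{supp}\chi$ are small and $n$ is large.

\medskip\noindent{\bf Step 4: case (E).}
Now $x_0$ and $v$ are arbitrary. Take $\theta(t)=ct$, $E=E_{lm}$ and $y=\varepsilon^2Y$. Then \eqref{eq:conj} holds with $(a,a')=(4,2)$. The pair $(L_0,B_0)$ is the traction problem for an elastic half-space, with tangential wave vector $m\nabla_\Gamma\varphi(x)$ and Laplace parameter
\[
s=\gamma\tau^{-2}+ilc .
\]
Its quadratic form is $s^2\nm V^2+\mathcal E(V)$, where the elastic energy satisfies $\mathcal E(V)\ge0$ and $\nm{V'}^2\le C(\mathcal E(V)+m^2\nm V^2)$. Multiplication by $\bar s$ gives coercivity with polynomial constants, so $(*)$ holds.

We use the classical solution of Lamb's problem; see \cite{Ach}. It gives $H_{lm}=H(m,s)$, where
\[
H(m,s)=\frac{s^2\eta_P}{\mu^2\big[(2m^2+s^2/\mu)^2-4m^2\eta_P\eta_S\big]},
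\]
with $\eta_S=(m^2+s^2/\mu)^{1/2}$ and $\eta_P=(m^2+s^2/(\lambda+2\mu))^{1/2}$. For $m=1$, the only zeros of the denominator in $\re s\ge0$ are a double zero at $0$ and simple zeros at $\pm ic_R$. Here $c_R\in(0,\sqrt\mu)$ is the Rayleigh speed. Also $H(1,ic')>0$ for $0\le c'<c_R$, and $H(1,s)=O(1/|s|)$ at infinity. By homogeneity there is thus $h>0$ with
\begin{equation}\label{eq:Rayleigh}
H(m,s)=\frac{h|m|}{s^2+c_R^2m^2}+O\Big(\frac1{|m|+|s|}\Big),\qquad\re s>0 .
\end{equation}
In particular, $|H(m,s)|\le C/\re s$.

For $\beta,\gamma_1>0$ put $c=c_R+\beta$, $\gamma=\gamma_1\beta$ and $h_0=h/(2c_R\beta)$. Then $|H_{lm}|/h_0\le C/\gamma_1$ for all modes. As $\beta\to0$, formula \eqref{eq:Rayleigh} gives, for each mode and uniformly in $\tau\in I$,
\[
\frac{H_{lm}}{h_0\tau^2}\to
\begin{cases}
-(\tau^2-il\gamma_1)^{-1}&\text{if }|l|=|m|=1,\\
0&\text{if }|l|\ne|m|.
\end{cases}
\]
First choose $\gamma_1$ small and $n$ large, so that the resonant limits are within $\delta/16$ of $-1$. This fixes the coefficients $c_{lm}$. Since $\sum_{l,m}\sup|c_{lm}|<\infty$, dominated convergence gives (a) and (b) for small $\beta$.
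\hfill$\blacksquare$

\end{document}
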